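\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{ThA}{Theorem A}
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\newtheorem{Def}{Definition}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\I{\mathcal I}
\newcommand\M{\mathcal M}
\newcommand\car{\mathbf 1}

\begin{document}

\title[Mean square displacement and localization]{Bounded mean square displacement implies exponential localization in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random Schr\"odinger operator on $\Z^d$ or $\R^d$ that has finite range of dependence and satisfies a Wegner estimate. Start a wave packet at the origin with energies in an interval $I$. We prove that, averaged over the disorder and over long times, the mass it sends beyond distance $R$ is at least of order $R^{1-d}$ times the measure of the set of energies in $I$ where complete localization fails. It follows that
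\begin{itemize}
\item in dimension three, a bounded mean square displacement forces pure point spectrum with exponentially decaying eigenfunctions, at any disorder,
\item in dimension $d\geq2$, a bounded moment of order $d-1$ gives complete localization at almost every energy of $I$, and a bounded moment of order $d$ gives it at every energy of $I$,
\item the same holds when the moments of the wave packet are replaced with the mean moments of the eigenfunctions.
\end{itemize}
The known converse to the multiscale analysis requires a moment of order larger than $11d$.
\vskip.3cm\noindent\textsc{R\'esum\'e.} Pour un op\'erateur de Schr\"odinger al\'eatoire en dimension trois, nous montrons qu'un d\'eplacement quadratique moyen born\'e entra\^{\i}ne la localisation exponentielle. En dimension $d\geq2$, un moment born\'e d'ordre $d-1$ entra\^{\i}ne la localisation compl\`ete \`a presque toute \'energie.
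\end{abstract}

\setcounter{section}{-1}
\maketitle

\section{Introduction}

We begin with the case of greatest physical interest, the Anderson model
\begin{equation*}
H_\omega=-\Delta+V_\omega\quad\text{on }\ell^2(\Z^3).
\end{equation*}
Here $-\Delta$ is the nearest neighbor Laplacian, and the values $(V_\omega(x))_{x\in\Z^3}$ are independent and identically distributed with a bounded, compactly supported density. Nothing is assumed on the strength of the disorder. For a bounded open interval $I$, the mean square displacement up to time $T$ is
\begin{equation*}
D_I(T)=\frac1T\int_0^T\E\Big(\sum_{x\in\Z^3}|x|^2\,
|\langle\delta_x,e^{-itH_\omega}\car_I(H_\omega)\delta_0\rangle|^2\Big)dt .
\end{equation*}
For this model, our main result reads as follows.

\begin{Th}\label{th:0}
Assume that $D_I$ is bounded, or only that $\liminf_{T\to\infty}D_I(T)/\log T=0$. Then
\begin{enumerate}
\item almost surely, the spectrum of $H_\omega$ in $I$ is pure point and the corresponding eigenfunctions decay exponentially;
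\item there is an open set $I'\subset I$ of full Lebesgue measure such that, for every compact interval $K\subset I'$ and every $p>0$,
\begin{equation*}
\E\Big(\sup_{t\in\R}\sum_{x\in\Z^3}|x|^p\,
|\langle\delta_x,e^{-itH_\omega}\car_K(H_\omega)\delta_0\rangle|^2\Big)<\infty .
\end{equation*}
\end{enumerate}
\end{Th}

\noindent Thus the three dimensional Anderson model has no phase in which the mean square displacement stays bounded while the eigenfunctions decay only like a power.

\vskip.2cm\noindent Since Anderson's work \cite{An}, localization has been understood in two ways: wave packets do not spread, and eigenfunctions decay exponentially. Spreading is usually measured by the mean square displacement. For instance, it defines the localization length used in the theory of the quantum Hall effect \cite{BES}. For general operators, exponential decay of the eigenfunctions does not bound this quantity \cite{DJLS}. For random operators, the multiscale analysis \cite{FS,DK} and the fractional moment method \cite{AM} give both properties, see \cite{BFM,GDB,DS,GK1,ASFH}. The set of energies where these methods apply is called the region of complete localization.

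In the converse direction, Aizenman, Schenker, Friedrich and Hundertmark \cite{ASFH} showed that a sufficiently fast power decay of the fractional moments of the Green function implies their exponential decay. The work closest to ours is that of Germinet and Klein \cite{GK2}, who proved that slow transport implies complete localization. Under a Wegner estimate linear in the volume, their Theorem~2.11 applies to a bounded moment of order $p>11d$, that is, $p>33$ when $d=3$. As far as we know, it was open whether the second moment is enough. Absolutely continuous spectrum has recently been announced for $d\geq3$ at weak disorder \cite{OAI}, and a known lower bound \cite{Gu} then makes $D_I$ grow like a power of $T$. The difficulty in Theorem~\ref{th:0} lies with energies where the spectrum is singular.

\vskip.2cm\noindent We lower the order of the moment to $d-1$. This exponent has a heuristic explanation in the spirit of Edwards and Thouless \cite{ET}. Let $\Theta$ be the mass that travels farther than $R$. A cube of side $R$ then contains about $R^d\Theta$ escaping states per unit of energy. Escaping takes a time of order at least $R$, so the width of each of these states is at most of order $1/R$. The ratio of width to spacing is thus at most of order $R^{d-1}\Theta$, and localization should follow once this ratio is small.

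A proof that reaches $p=2$ in dimension three can lose no power of $R$ in this argument. Such losses occur in the usual passage to real energies through the Wegner estimate. We therefore work at complex energies, and we measure decay by comparing the norms of a local solution of $(H_\omega-z)u=0$ on two concentric cubes. This ratio is at most $1$ and depends only on the potential in the larger cube. We start at $\im z\asymp1/R$, where the finite speed of propagation gives decay on the scale $R$. We then show that, as long as the escaping mass is small, $\im z$ can be divided by a very large constant while the decay length is multiplied only by $256$. The resolvent at the old energy controls the resonances at the new one, at a cost that does not depend on the scale. The Wegner estimate takes over only when $\im z$ is below the mean level spacing.

Some ingredients are borrowed. Squaring a small probability by using two distant regions is the basic step of the multiscale analysis \cite{FS,DK}. The passage from moments to resolvents by Plancherel's theorem is used in \cite{GK2}, and inductions that lower $\im z$ step by step are familiar from random matrix theory \cite{ESY}. Our argument ends by verifying the starting hypothesis of the bootstrap multiscale analysis \cite{GK1}.

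\section{The main results}

Our results hold in any dimension, on the lattice and in the continuum. We write $|x|$ for the sup norm, $\langle x\rangle=(1+|x|^2)^{1/2}$, $|B|$ for the Lebesgue measure of $B\subset\R$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. For $x\in\Z^d$ and an integer $r\geq0$, let
\begin{equation*}
\Lambda_r(x)=\{y;\ |y-x|<r+1/2\},\qquad\Lambda_r=\Lambda_r(0),
\end{equation*}
a cube in $\Z^d$ or $\R^d$. The indicator of the unit cell $\Lambda_0(x)$ is $\chi_x$, the indicator of $\Lambda_r$ is $\car_r$, and $\car_r^c=1-\car_r$. We set $\|u\|_\Lambda=\|\car_\Lambda u\|$.

\subsection{The random model}
Let $H=H_\omega=-\Delta+V_\omega$ act on $\mathcal H=\ell^2(\Z^d)$ or $L^2(\R^d)$. The potential is real, measurable, $\Z^d$-ergodic and bounded by a deterministic constant. For $L\in2\N$, let $H_L$ be the restriction of $H$ to the cube of side $L$ centered at $0$, with Dirichlet or periodic boundary conditions. We fix a bounded open interval $\I$ and make two assumptions throughout.
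\begin{description}
\item[(IAD)] There is $R_0>0$ such that the restrictions of $V_\omega$ to two sets at distance larger than $R_0$ are independent.
\item[(W)] There is $C_W>0$ such that $\E\,\tr\car_B(H_L)\leq C_W|B|L^d$ for all intervals $B\subset\I$ and all large $L$.
\end{description}

\begin{Rem}
For the model of Theorem~\ref{th:0}, (W) holds on every interval \cite{We}. It also holds for continuum Anderson models with a bounded, nonnegative, compactly supported single site potential that is positive on an open set, when the couplings have a bounded, compactly supported density \cite{CHK}.
\end{Rem}

The density of states measure $N(B)=\E\|\car_B(H)\chi_0\|_2^2$ is finite on bounded sets. It is the vague limit of the normalized eigenvalue counting measures of $H_L$ (see \cite{PF}). Hence (W) gives
\begin{equation}\label{eq:dos}
N(B)\leq C_W|B|\quad\text{for all Borel sets }B\subset\I .
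\end{equation}

\subsection{The localized regime}
Let $\Xi\subset\I$ be the region of complete localization, that is, the open set of energies at which the conclusions of the bootstrap multiscale analysis hold \cite[Section~2]{GK3}. It contains the spectral gaps. For $L\in6\N$, let $\Gamma_L=\car_{L/2-1}-\car_{L/2-2}$, and let $\chi^{(L)}$ be the indicator of $\{|y|<L/6\}$. All we need to know about $\Xi$ is the following result, for which we refer to \cite[Section~3]{GK1} and \cite[Theorem~4.2]{GK2}. See also \cite{GK3,Kl}, which cover the lattice.

\begin{ThA}[Germinet and Klein]
\begin{enumerate}
\item If $E\in\I$ satisfies
\begin{equation}\label{eq:start}
\limsup_{L\to\infty,\ L\in6\N}\P\big(E\notin\sigma(H_L),\
\|\Gamma_L(H_L-E)^{-1}\chi^{(L)}\|\leq L^{-d-1}\big)=1,
\end{equation}
then $E\in\Xi$.
\item Almost surely, the spectrum of $H$ in $\Xi$ is pure point, with exponentially decaying eigenfunctions. For every compact interval $K\subset\Xi$ and every $\zeta\in(0,1)$,
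\begin{equation*}
\E\Big(\sup_{|g|\leq1}\|\chi_xg(H)\car_K(H)\chi_0\|_2^2\Big)\leq C_{K,\zeta}\,e^{-|x|^\zeta},\qquad x\in\Z^d,
\end{equation*}
where the supremum runs over Borel functions.
\end{enumerate}
\end{ThA}

\subsection{The escaping mass}
Fix an open interval $I$ and a Borel function $f:\R\to[0,1]$ that has compact support in $\I$ and equals $1$ on $I$. The cutoff $f$ may be smooth, or it may be $\car_I$. Define
\begin{equation*}
\theta(t,R)=\E\,\|\car_R^c\,e^{-itH}f(H)\chi_0\|_2^2,\qquad
\Theta(T,R)=\frac1T\int_0^T\theta(t,R)\,dt .
\end{equation*}
Both quantities are nonincreasing in $R$.

\begin{Th}\label{th:tail}
There is $c>0$ with the following property. For every compact interval $J\subset I$, there is $R_J$ such that, for all integers $R\geq R_J$ and all $T\geq R^{2d+1}$,
\begin{enumerate}
\item one has
\begin{equation*}
\Theta(T,R)\geq c\,|J\setminus\Xi|\,R^{1-d}-e^{-R};
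\end{equation*}
\item if $J\not\subset\Xi$, then $\Theta(T,\rho)\geq c\rho^{-d}$ for some integer $\rho\in[R,R^2]$.
\end{enumerate}
\end{Th}

\subsection{The moments of the position}
For $p>0$, set
\begin{equation*}
\M_p(T)=\frac1T\int_0^T\E\,\|\langle x\rangle^{p/2}e^{-itH}f(H)\chi_0\|_2^2\,dt .
\end{equation*}

\begin{Th}\label{th:mom}
Let $d\geq2$.
\begin{enumerate}
\item There is $c>0$ such that
\begin{equation*}
\liminf_{T\to\infty}\frac{\M_{d-1}(T)}{\log T}\geq c\,|I\setminus\Xi| .
\end{equation*}
If the left hand side vanishes then, almost surely, the spectrum of $H$ in $I$ is pure point with exponentially decaying eigenfunctions.
\item If $I\not\subset\Xi$, then $\displaystyle\liminf_{T\to\infty}\frac{\M_d(T)}{\log\log T}>0$.
\end{enumerate}
\end{Th}

\noindent Theorem~\ref{th:0} is the case $d=3$, $f=\car_I$ of point (1), combined with Theorem~A(2) on $I'=I\cap\Xi$.

Let $\Xi_p$ be the set of energies in $\I$ that have a neighborhood $I$ for which $\M_p$, with $f=\car_I$, is bounded. Theorem~A(2) gives $\Xi\subset\Xi_p$ for every $p$. Theorem~\ref{th:mom} then shows that
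\begin{equation*}
\Xi_d=\Xi\qquad\text{and}\qquad|\Xi_{d-1}\setminus\Xi|=0 .
\end{equation*}

\begin{Rem}
In dimension three, we do not exclude a Lebesgue null set of energies in $\Xi_2\setminus\Xi$. By \eqref{eq:dos}, such a set almost surely carries no spectral weight. For $d\geq4$, we do not decide whether the second moment suffices. We do not claim that the logarithmic rates are optimal.
\end{Rem}

\subsection{The moments of the eigenfunctions}
There is also a version that does not involve time. Let $P_\lambda$ be the projector on $\ker(H-\lambda)$.

\begin{Th}\label{th:eig}
Let $d\geq2$, and let $I$ be an open interval with closure in $\I$. Assume that the spectrum of $H$ in $I$ is almost surely pure point, and set
\begin{equation*}
S_p=\E\sum_{\lambda\in I}\|\langle x\rangle^{p/2}P_\lambda\chi_0\|_2^2 .
\end{equation*}
If $S_{d-1}<\infty$, then $|I\setminus\Xi|=0$ and, almost surely, all eigenfunctions with eigenvalue in $I$ decay exponentially. If $S_d<\infty$, then $I\subset\Xi$.
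\end{Th}

\subsection{A localization criterion at complex energies}
The three theorems above rest on one criterion. For $\im z>0$ and an integer $r\geq1$, let $G_z=(H-z)^{-1}$ and
\begin{equation*}
\tau(z,r)=\im z\cdot\E\,\|\car_{30r}^c\,G_z\,\car_{16r}\|\in[0,1].
\end{equation*}
The norm here is the operator norm. We use two constants that depend only on $d$:
\begin{equation}\label{eq:const}
A=2^{36d+48},\qquad q=\big(648\cdot61^{2d}A^2\big)^{-1}.
\end{equation}

\begin{Th}\label{th:crit}
There is $C_0\geq1$ such that the following holds. Let $R>\max(C_0,R_0)$ be an integer, and set
\begin{equation}\label{eq:scales}
\eta_j=\frac{C_0}{RA^j}\quad(j\geq0),\qquad r_j=16\cdot256^{j-1}R\quad(j\geq1).
\end{equation}
Let $E\in\I$. Assume that, for each $j\geq1$, there is a real $E_j$ with
\begin{equation*}
|E_j-E|\leq\eta_j\qquad\text{and}\qquad\tau(E_j+i\eta_j,r_j)\leq q^3 .
\end{equation*}
Then $E\in\Xi$.
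\end{Th}

\noindent The essential point is that the threshold $q^3$ does not depend on $R$ or $j$.

\subsection{Outline of the article}
Section~\ref{sec:local} compares local solutions at two complex energies and derives two recursive inequalities. We iterate them in section~\ref{sec:crit} to obtain Theorem~\ref{th:crit}. Section~\ref{sec:transport} relates $\tau$ to the escaping mass and proves Theorems~\ref{th:tail}, \ref{th:mom} and~\ref{th:eig}. Two elementary facts about local solutions are proved in the appendix.

\section{The decay of local solutions}\label{sec:local}

\subsection{Definitions and first properties}
In the continuum, a test function for a cube $\Lambda$ is an element of $C_c^\infty(\Lambda)$. On the lattice, it is a function supported on the sites of $\Lambda$ whose neighbors all lie in $\Lambda$. Scalar products are antilinear in the first variable.

\begin{Def}
A vector $u\in\mathcal H$ is a \emph{$z$-solution in $\Lambda$} if $\langle(H-\bar z)\varphi,u\rangle=0$ for every test function $\varphi$ for $\Lambda$. For cubes $\Lambda\subset\Lambda'$, we denote by $\kappa_z(\Lambda,\Lambda')$ the smallest $\kappa\in[0,1]$ such that
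\begin{equation*}
\|u\|_\Lambda\leq\kappa\,\|u\|_{\Lambda'}\quad\text{for all $z$-solutions $u$ in }\Lambda' .
\end{equation*}
For $x\in\Z^d$ and an integer $r\geq1$, we set
\begin{equation*}
\kappa_z(x,r)=\kappa_z(\Lambda_r(x),\Lambda_{2r}(x)),\qquad k(z,r)=\E\,\kappa_z(0,r).
\end{equation*}
\end{Def}

\noindent A $z$-solution in $\Lambda'$ is a $z$-solution in every smaller cube. The property involves only the restrictions of $u$ and $V_\omega$ to $\Lambda'$. In particular, $\kappa_z(\Lambda,\Lambda')$ is a function of the potential in $\Lambda'$, and it is measurable (see section~\ref{sec:meas}). By stationarity, $\E\,\kappa_z(x,r)=k(z,r)$ for all $x\in\Z^d$.

If $v$ vanishes on $\Lambda'$, then $G_zv$ is a $z$-solution in $\Lambda'$, of norm at most $\|v\|/\im z$. Moreover, $H$ commutes with complex conjugation, so $G_z^*$ is the complex conjugate of $G_z$. Therefore
\begin{equation}\label{eq:green}
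\|(1-\car_{\Lambda'})G_z\car_\Lambda\|=\|\car_\Lambda G_z(1-\car_{\Lambda'})\|\leq\frac{\kappa_z(\Lambda,\Lambda')}{\im z}.
\end{equation}

The next lemma, proved in section~\ref{sec:ball}, expresses the finite speed of propagation.

\begin{Le}\label{le:ball}
For every integer $K\geq1$, there is $C_K\geq1$ such that, for all $\omega$, all $r\geq1$ and all $z$ with $\re z\in\I$ and $0<\im z\leq1$,
\begin{equation*}
\kappa_z(0,r)\leq\Big(\frac{C_K}{r\,\im z}\Big)^K .
\end{equation*}
\end{Le}

\subsection{Lowering the imaginary part}
Until the end of section~\ref{sec:local}, $z$ and $z'$ are two energies such that
\begin{equation}\label{eq:pair}
\im z=\eta>0,\qquad\im z'=\eta/A,\qquad|z'-z|\leq2\eta .
\end{equation}
Set $\gamma=z'-z$. Then $\|\gamma G_z\|\leq2$ and $\|\gamma G_{z'}\|\leq2A$.

\begin{Le}\label{le:w}
Let $u$ be a $z'$-solution in $\Lambda$, and set $w=(1-\gamma G_z)u$. Then $w$ is a $z$-solution in $\Lambda$, and
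\begin{equation*}
u=(1+\gamma G_{z'})w,\qquad\|w\|\leq3\|u\|,\qquad\|u\|\leq3A\|w\| .
\end{equation*}
\end{Le}

\begin{proof}
Let $\varphi$ be a test function for $\Lambda$. As $u$ is a $z'$-solution, $\langle(H-\bar z)\varphi,u\rangle=\gamma\langle\varphi,u\rangle$. We also have $\langle(H-\bar z)\varphi,\gamma G_zu\rangle=\gamma\langle\varphi,u\rangle$. Subtracting shows that $w$ is a $z$-solution. The resolvent identity $G_{z'}-G_z=\gamma G_{z'}G_z$ gives $(1+\gamma G_{z'})(1-\gamma G_z)=1$, and the bounds on the norms follow.
\end{proof}

Fix an integer $r>R_0$ and write $Q_m=\Lambda_{mr}$. Define
\begin{equation*}
b=\sum_{x\in r\Z^d,\ |x|\leq30r}\kappa_z(x,r),\qquad\text{so that}\qquad\E\,b=61^d\,k(z,r).
\end{equation*}
The cubes $\Lambda_r(x)$ with $x\in r\Z^d$ and $|x|\leq mr$ cover $Q_m$, and the corresponding cubes $\Lambda_{2r}(x)$ lie in $Q_{m+2}$. Hence
\begin{equation}\label{eq:cover}
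\kappa_z(Q_m,Q_{m+2})\leq b\qquad\text{for }1\leq m\leq30 .
\end{equation}

A $z'$-solution could be much larger inside a cube than near its boundary, because of a resonance. The following estimate of Caccioppoli type bounds this amplification by a constant when $b$ is small.

\begin{Le}\label{le:cacc}
Assume that $b\leq1/(30A)$, and let $1\leq m\leq26$. Every $z'$-solution $u$ in $Q_{m+4}$ satisfies
\begin{equation*}
\|u\|_{Q_{m+4}}\leq18A\,\|u\|_{Q_{m+4}\setminus Q_m}.
\end{equation*}
\end{Le}

\begin{proof}
We may assume that $u$ vanishes outside $Q_{m+4}$. Write $u=u_1+u_2$ with $u_1=\car_{Q_m}u$, and let $w$ be as in Lemma~\ref{le:w}. As $w$ is a $z$-solution in $Q_{m+4}$, \eqref{eq:cover} gives
\begin{equation*}
\|w\|_{Q_{m+2}}\leq b\|w\|\leq3b\|u\| .
\end{equation*}
Outside $Q_{m+2}$, we have $w=(1-\gamma G_z)u_2-\gamma G_zu_1$. By \eqref{eq:green} and \eqref{eq:cover},
\begin{equation*}
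\|(1-\car_{Q_{m+2}})w\|\leq3\|u_2\|+2b\|u\| .
\end{equation*}
Consequently
\begin{equation*}
\|u\|\leq3A\|w\|\leq9A\|u_2\|+15Ab\|u\|\leq9A\|u_2\|+\tfrac12\|u\|.\qedhere
\end{equation*}
\end{proof}

\subsection{Two recursive inequalities}
The first inequality below provides an initial scale at the new energy $z'$. The second one carries the decay to all larger scales.

\begin{Pro}\label{pro:rec}
Let $z,z'$ satisfy \eqref{eq:pair}, and let $r>R_0$ be an integer. Then
\begin{align}
k(z',16r)&\leq\frac1{2q}\big(k(z,r)+\tau(z',r)\big),\label{eq:seed}\\
k(z',16r)&\leq\frac1{2q}\big(k(z,r)+k(z',r)^2\big).\label{eq:square}
\end{align}
\end{Pro}

\begin{proof}
Recall that $1/(2q)=324\cdot61^{2d}A^2$ and that $\kappa_{z'}(0,16r)=\kappa_{z'}(Q_{16},Q_{32})$. Let $u$ be a $z'$-solution in $Q_{32}$ that vanishes outside $Q_{32}$.

We first prove \eqref{eq:seed}. Let $w$ be as in Lemma~\ref{le:w}. By \eqref{eq:cover}, $\|\car_{30r}w\|\leq3b\|u\|$. Splitting $w$ in the formula $u=(1+\gamma G_{z'})w$, we get
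\begin{align*}
\|u\|_{Q_{16}}&\leq3A\,\|\car_{30r}w\|+2\eta\,\|\car_{16r}G_{z'}\car^c_{30r}\|\,\|w\|\\
&\leq\big(9Ab+6A\,\im z'\,\|\car_{16r}G_{z'}\car^c_{30r}\|\big)\|u\| .
\end{align*}
So the last bracket bounds $\kappa_{z'}(0,16r)$. By the equality in \eqref{eq:green}, its expectation is $9\cdot61^dA\,k(z,r)+6A\,\tau(z',r)$. This proves \eqref{eq:seed}.

We turn to \eqref{eq:square}. For $m\in\{16,26\}$, set
\begin{equation*}
X_m=\sum_{x\in r\Z^d,\ mr\leq|x|\leq(m+4)r}\kappa_{z'}(x,r).
\end{equation*}
The cubes $\Lambda_r(x)$ in this sum cover $Q_{m+4}\setminus Q_m$. To see this, round each coordinate of the center of a unit cell towards $0$ to a multiple of $r$. The cubes $\Lambda_{2r}(x)$ lie in $Q_{m+6}$, so that
\begin{equation*}
\|u\|_{Q_{m+4}\setminus Q_m}\leq X_m\|u\|_{Q_{m+6}} .
\end{equation*}
If $b\leq1/(30A)$, two applications of Lemma~\ref{le:cacc} give
\begin{equation*}
\|u\|_{Q_{20}}\leq18A\,X_{16}\|u\|_{Q_{22}},\qquad
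\|u\|_{Q_{30}}\leq18A\,X_{26}\|u\|_{Q_{32}} .
\end{equation*}
Otherwise we use $\kappa_{z'}\leq1<30Ab$. In both cases,
\begin{equation}\label{eq:prod}
\kappa_{z'}(0,16r)\leq324A^2X_{16}X_{26}+30Ab .
\end{equation}
The variable $X_{16}$ depends on the potential in the unit cells with centers $|y|\leq22r$, and $X_{26}$ on the potential in those with centers $|y|\geq24r$. These two sets are at distance at least $2r-1>R_0$. By (IAD), $X_{16}$ and $X_{26}$ are independent. Each has expectation at most $61^dk(z',r)$. Taking the expectation of \eqref{eq:prod} yields \eqref{eq:square}.
\end{proof}

\section{The proof of Theorem~\ref{th:crit}}\label{sec:crit}

\subsection{The induction}
For an integer $\ell>R_0$, we say that $z$ is \emph{$\ell$-good} if
\begin{equation*}
k(z,16^n\ell)\leq q^{n+2}\qquad\text{for all integers }n\geq0 .
\end{equation*}

\begin{Le}\label{le:step}
Let $z,z'$ satisfy \eqref{eq:pair}. If $z$ is $\ell$-good and $\tau(z',16\ell)\leq q^3$, then $z'$ is $256\ell$-good.
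\end{Le}

\begin{proof}
We show by induction on $n$ that $k(z',16^{n+2}\ell)\leq q^{n+2}$. For $n=0$, \eqref{eq:seed} with $r=16\ell$ gives the bound $(q^3+q^3)/(2q)=q^2$. If the claim holds for $n$, then \eqref{eq:square} with $r=16^{n+2}\ell$ gives
\begin{equation*}
k(z',16^{n+3}\ell)\leq\frac{q^{n+4}+q^{2n+4}}{2q}\leq q^{n+3}.\qedhere
\end{equation*}
\end{proof}

Fix an integer $K$ with $16^{-K}\leq q$, and set $C_0=256\,C_K$. Let $R$, $E$ and $(E_j)_{j\geq1}$ be as in Theorem~\ref{th:crit}. Put $E_0=E$ and $z_j=E_j+i\eta_j$. Since $\eta_0=C_0/R\leq1$, Lemma~\ref{le:ball} gives
\begin{equation*}
k(z_0,16^nR)\leq16^{-(n+2)K}\leq q^{n+2},
\end{equation*}
so $z_0$ is $R$-good. For $j\geq1$, we have $|E_j-E_{j-1}|\leq\frac32\eta_{j-1}$ and $|\eta_j-\eta_{j-1}|\leq\eta_{j-1}$. Hence the pair $(z_{j-1},z_j)$ satisfies \eqref{eq:pair}. By Lemma~\ref{le:step} and the hypothesis on $\tau$, each $z_j$ is $256^jR$-good.

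We use this information at the scale $\rho_j=16^j\,256^jR=2^{12j}R$. Set $L_j=6\rho_j$. By \eqref{eq:const}, $A^{-j}=(6R/L_j)^{3d+4}$ and $q\leq A^{-2}$. Thus, as $j\to\infty$ with $R$ fixed,
\begin{equation}\label{eq:final}
\eta_j=O\big(L_j^{-3d-4}\big),\qquad k(z_j,\rho_j)\leq q^{j+2}=O\big(L_j^{-6d-8}\big).
\end{equation}

\subsection{Reaching the real axis}
We verify \eqref{eq:start} along the sequence $L=L_j$, and drop the index $j$. Set $\delta=L^{-d-1}$. By (W), \eqref{eq:final} and Markov's inequality, the event
\begin{equation*}
\dist(E,\sigma(H_L))\geq\delta,\qquad\kappa_z(0,\rho)\leq L^{-2d-3}
\end{equation*}
has a probability that tends to $1$. We work on this event, with $j$ so large that $|z-E|\leq2\eta\leq\delta/2$. Then $\|(H_L-E)^{-1}\|\leq1/\delta$ and $\|(H_L-z)^{-1}\|\leq2/\delta$.

The support of $\Gamma_L$ does not meet $\Lambda_{2\rho}$. So, for any $v$, the function $(H_L-z)^{-1}\Gamma_Lv$, extended by $0$, is a $z$-solution in $\Lambda_{2\rho}$. Since $\chi^{(L)}\leq\car_\rho$, it follows that
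\begin{equation*}
\|\chi^{(L)}(H_L-z)^{-1}\Gamma_L\|\leq\frac{2\kappa_z(0,\rho)}\delta\leq2L^{-d-2}.
\end{equation*}
By the resolvent identity and \eqref{eq:final},
\begin{equation*}
\|(H_L-E)^{-1}-(H_L-z)^{-1}\|\leq\frac{4\eta}{\delta^2}=O(L^{-d-2}).
\end{equation*}
For large $j$, we obtain $\|\chi^{(L)}(H_L-E)^{-1}\Gamma_L\|\leq L^{-d-1}$. Taking the adjoint gives \eqref{eq:start}, and Theorem~A(1) shows that $E\in\Xi$.\qed

\section{The transport estimates}\label{sec:transport}

\subsection{From the resolvent to the escaping mass}
Set $F=f(H)$, $U_t=e^{-itH}$ and $N_f=\E\|F\chi_0\|_2^2<\infty$. For $z=E+i\eta$, define
\begin{equation*}
h(z,r)=\eta^2\,\E\,\|\car_{30r}^c\,G_zF^2\,\car_{16r}\|_2^2 .
\end{equation*}

\begin{Le}\label{le:h}
For all $E\in\R$, $\eta>0$, $T>0$ and all integers $r\geq1$,
\begin{gather}
h(E+i\eta,r)\leq\pi C_W\,\eta\,(33r)^d,\label{eq:h1}\\
\int_\R h(E+i\eta,r)\,dE\leq\pi\eta\,(47r)^d\big(8\,\Theta(T,7r)+N_f\,e^{-\eta T}\big).\label{eq:h2}
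\end{gather}
\end{Le}

\begin{proof}
The cube $\Lambda_{16r}$ contains at most $(33r)^d$ unit cells. By stationarity,
\begin{equation*}
h(z,r)\leq\eta^2(33r)^d\int\frac{f(\lambda)^4}{|\lambda-z|^2}\,dN(\lambda).
\end{equation*}
As $f$ is supported in $\I$, \eqref{eq:dos} gives \eqref{eq:h1}.

Next, set $\Phi(t)=\E\|\car_{30r}^cU_tF^2\car_{16r}\|_2^2$. Since $G_z=i\int_0^\infty e^{itz}U_t\,dt$, Plancherel's theorem gives
\begin{equation}\label{eq:planch}
\int_\R h(E+i\eta,r)\,dE=2\pi\eta^2\int_0^\infty e^{-2\eta t}\Phi(t)\,dt .
\end{equation}
For all $t$, we have $\Phi(t)\leq(33r)^dN_f$. To improve on this for $t\leq T/2$, write
\begin{equation*}
U_tF^2=U_{t+s}F\,(\car_{23r}+\car_{23r}^c)\,U_{-s}F .
\end{equation*}
As $U_sF$ is a contraction for every $s$,
\begin{equation*}
\|\car_{30r}^cU_tF^2\car_{16r}\|_2\leq\|\car_{30r}^cU_{t+s}F\car_{23r}\|_2+\|\car_{23r}^cU_{-s}F\car_{16r}\|_2 .
\end{equation*}
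Square this inequality, decompose $\car_{23r}$ and $\car_{16r}$ into unit cells, and use stationarity. Complex conjugation shows that $\theta(-s,\cdot)=\theta(s,\cdot)$, so we obtain
\begin{equation*}
\Phi(t)\leq2(47r)^d\big(\theta(t+s,7r)+\theta(s,7r)\big).
\end{equation*}
Averaging over $s\in[0,T/2]$ gives $\Phi(t)\leq8(47r)^d\,\Theta(T,7r)$ for $0\leq t\leq T/2$. Splitting the integral in \eqref{eq:planch} at $T/2$ proves \eqref{eq:h2}.
\end{proof}

\subsection{The proof of Theorem~\ref{th:tail}}
Let $\delta_J=\dist(J,\R\setminus I)>0$, and let $\eta_j$, $r_j$ be given by \eqref{eq:scales}. The integer $R$ is large, depending on $J$, and $T\geq R^{2d+1}$. The constants $C$ and $c$ below do not depend on $J$, $R$ or $T$.

If $\dist(\re z,J)\leq\delta_J/2$, then $\|G_z(1-F^2)\|\leq2/\delta_J$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\tau(z,r)\leq h(z,r)^{1/2}+\frac{2\im z}{\delta_J}.
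\end{equation*}
Take $R$ so large that $2\eta_0/\delta_J\leq q^3/2$, which also gives $\eta_0\leq\delta_J/2$. Set $h_0=q^6/4$. Theorem~\ref{th:crit} then shows that, for each $E\in J\setminus\Xi$, there is $j\geq1$ such that
\begin{equation}\label{eq:fail}
h(E'+i\eta_j,r_j)>h_0\qquad\text{for all }E'\in[E-\eta_j,E+\eta_j].
\end{equation}

We now bound this index $j$. Since $r_j\leq256^jR$ and $256^d\leq A^{1/2}$,
\begin{equation}\label{eq:geom}
\eta_jr_j^d\leq C_0\,R^{d-1}A^{-j/2}.
\end{equation}
If $A^j>R^{2d-1}$, the right hand side is at most $C_0R^{-1/2}$. For large $R$, \eqref{eq:h1} then contradicts \eqref{eq:fail}. So $j$ belongs to
\begin{equation*}
\mathcal J=\{j\geq1;\ A^j\leq R^{2d-1}\}.
\end{equation*}
For $j\in\mathcal J$, we have $\eta_j\geq R^{-2d}$ and, by \eqref{eq:const}, $256^j\leq R^{1/2}$. Hence, for large $R$,
\begin{equation}\label{eq:range}
\eta_jT\geq R\qquad\text{and}\qquad R\leq7r_j\leq R^2 .
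\end{equation}

To prove point (1), we use \eqref{eq:fail} at $E'=E$ and Markov's inequality, followed by \eqref{eq:h2}, \eqref{eq:geom} and \eqref{eq:range}. As $\Theta$ is nonincreasing in its second argument, this gives
\begin{align*}
|J\setminus\Xi|&\leq\frac1{h_0}\sum_{j\in\mathcal J}\int_\R h(E+i\eta_j,r_j)\,dE\\
&\leq C\,R^{d-1}\big(\Theta(T,R)+e^{-R}\big)\sum_{j\geq1}A^{-j/2}.
\end{align*}
The last sum is at most $1$, and point (1) follows.

To prove point (2), pick $E\in J\setminus\Xi$ and $j\in\mathcal J$ satisfying \eqref{eq:fail}. Integrating \eqref{eq:fail} over $E'$ and using \eqref{eq:h2} and \eqref{eq:range}, we find
\begin{equation*}
2h_0\leq\pi(47r_j)^d\big(8\,\Theta(T,7r_j)+N_fe^{-R}\big).
\end{equation*}
Since $r_j\leq R^2$, the term containing $e^{-R}$ is smaller than $h_0$ for large $R$. Thus $\rho=7r_j\in[R,R^2]$ satisfies $\Theta(T,\rho)\geq c\rho^{-d}$.\qed

\subsection{The proof of Theorem~\ref{th:mom}}
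For $p>0$, we have the pointwise bound $\sum_{n\geq0}2^{np}\car^c_{2^n}\leq(1-2^{-p})^{-1}\langle x\rangle^p$. Therefore
\begin{equation}\label{eq:dyadic}
\M_p(T)\geq(1-2^{-p})\sum_{n\geq0}2^{np}\,\Theta(T,2^n).
\end{equation}

Take $p=d-1$ and a compact interval $J\subset I$. By Theorem~\ref{th:tail}(1), each $n$ with $R_J\leq2^n\leq T^{1/(2d+1)}$ contributes at least $c|J\setminus\Xi|-2^{n(d-1)}e^{-2^n}$ to the sum. The number of such $n$ is asymptotic to $\log T/((2d+1)\log2)$, and the error terms are summable. Hence
\begin{equation*}
\liminf_{T\to\infty}\frac{\M_{d-1}(T)}{\log T}\geq c'\,|J\setminus\Xi|,
\end{equation*}
with $c'>0$ independent of $J$. Letting $J$ increase to $I$ gives the inequality in point (1).

Suppose now that $|I\setminus\Xi|=0$. By \eqref{eq:dos} and stationarity, $\E\|\car_{I\setminus\Xi}(H)\chi_x\|_2^2=0$ for every $x\in\Z^d$. Thus
\begin{equation}\label{eq:null}
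\car_{I\setminus\Xi}(H)=0\quad\text{almost surely}.
\end{equation}
Together with Theorem~A(2), this completes the proof of point (1).

For point (2), choose a compact interval $J\subset I$ with $J\not\subset\Xi$, and an integer $R\geq\max(R_J,2)$. Set $R^{(m)}=R^{3^m}$ for $m\geq0$. If $(R^{(m)})^{2d+1}\leq T$, Theorem~\ref{th:tail}(2) provides $\rho\in[R^{(m)},(R^{(m)})^2]$ with $\Theta(T,\rho)\geq c\rho^{-d}$. The integer $n$ such that $\rho/2<2^n\leq\rho$ then satisfies
\begin{equation*}
2^{nd}\,\Theta(T,2^n)\geq c\,2^{-d}.
\end{equation*}
The intervals $(R^{(m)}/2,(R^{(m)})^2]$ are disjoint, so distinct values of $m$ give distinct values of $n$. The number of admissible $m$ is asymptotic to $\log\log T/\log3$. We conclude by \eqref{eq:dyadic} with $p=d$.\qed

\subsection{The proof of Theorem~\ref{th:eig}}
Take $f=\car_I$. For $\varphi\in\mathcal H$, we have almost surely $\car_I(H)\varphi=\sum_{\lambda\in I}P_\lambda\varphi$. As $\car_R^c$ is bounded, the cross terms vanish in the time average, and
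\begin{equation*}
\lim_{T\to\infty}\frac1T\int_0^T\|\car_R^cU_t\car_I(H)\varphi\|^2dt=\sum_{\lambda\in I}\|\car_R^cP_\lambda\varphi\|^2 .
\end{equation*}
Sum over an orthonormal basis of the range of $\chi_0$ and take the expectation. Since $N_f<\infty$, dominated convergence gives
\begin{equation*}
\Theta(\infty,R):=\lim_{T\to\infty}\Theta(T,R)=\E\sum_{\lambda\in I}\|\car_R^cP_\lambda\chi_0\|_2^2 .
\end{equation*}
If $S_p<\infty$, dominated convergence again shows that $R^p\,\Theta(\infty,R)\to0$ as $R\to\infty$.

When $p=d-1$, let $T\to\infty$ and then $R\to\infty$ in Theorem~\ref{th:tail}(1). This gives $|J\setminus\Xi|=0$ for every compact interval $J\subset I$. The exponential decay of the eigenfunctions follows from \eqref{eq:null} and Theorem~A(2).

When $p=d$, suppose that some compact interval $J\subset I$ is not contained in $\Xi$. For fixed $R\geq R_J$, the integer $\rho$ in Theorem~\ref{th:tail}(2) takes finitely many values, so one of them occurs for arbitrarily large $T$. Hence $\rho^d\,\Theta(\infty,\rho)\geq c$ for arbitrarily large $\rho$, a contradiction.\qed

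\section{Appendix}

\subsection{The proof of Lemma~\ref{le:ball}}\label{sec:ball}
Write $z=E+i\eta$. We first show that there is $C\geq1$, depending only on $d$, $\I$ and the bound on the potential, such that
\begin{equation}\label{eq:flux}
\kappa_z(\Lambda_m,\Lambda_n)^2\leq\frac{C}{\eta\,(n-m)}\qquad\text{for all integers }0\leq m<n .
\end{equation}
Let $u$ be a $z$-solution in $\Lambda_n$ that vanishes outside $\Lambda_n$.

On the lattice, set $\psi(x)=\min\big(1,(n-|x|)_+/(n-m)\big)$. Then $\psi u$ is a test function for $\Lambda_n$, so $\langle\psi u,(H-z)u\rangle=0$. Taking the imaginary part, we get
\begin{equation*}
\eta\,\|u\|_{\Lambda_m}^2\leq\eta\,\langle u,\psi u\rangle\leq\tfrac12\|[\psi,\Delta]\|\,\|u\|^2\leq\frac d{n-m}\|u\|^2 .
\end{equation*}

In the continuum, $u\in H^2_{\mathrm{loc}}(\Lambda_n)$ by elliptic regularity. Choose $\psi\in C_c^\infty(\Lambda_n)$ with values in $[0,1]$, equal to $1$ on $\Lambda_m$, and with gradient bounded by $C/(n-m)$. Multiplying the equation by $\psi^2\bar u$ and integrating by parts gives
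\begin{equation*}
\|\psi\nabla u\|^2+2\langle u\nabla\psi,\psi\nabla u\rangle+\langle\psi u,(V_\omega-z)\psi u\rangle=0 .
\end{equation*}
The real part yields $\|\psi\nabla u\|\leq C\|u\|$. The imaginary part then yields
\begin{equation*}
\eta\,\|\psi u\|^2\leq2\|u\nabla\psi\|\,\|\psi\nabla u\|\leq\frac{C}{n-m}\|u\|^2 .
\end{equation*}
This proves \eqref{eq:flux} in both cases.

Set $C_K=4KC$. If $r<4K$, the lemma follows from $\kappa_z\leq1$ and $\eta\leq1$. Otherwise, let $s=\lfloor r/(2K)\rfloor\geq r/(4K)$. Applying \eqref{eq:flux} to the $2K$ pairs $(\Lambda_{r+(\nu-1)s},\Lambda_{r+\nu s})$, $1\leq\nu\leq2K$, and multiplying the results gives $\kappa_z(0,r)\leq(C/(\eta s))^K\leq(C_K/(\eta r))^K$.\qed

\subsection{The measurability of $\kappa_z$}\label{sec:meas}
Let $\im z>0$. Choose a deterministic, finite or countable, linearly independent family $(\varphi_n)$ of test functions for $\Lambda'$ whose span is dense among all test functions. In the continuum, density is meant in the $H^2$ norm. The vectors $(H-\bar z)\varphi_n$ are linearly independent, are supported in $\Lambda'$, and depend measurably on the potential in $\Lambda'$. By the Gram--Schmidt procedure, the orthogonal projector $\Pi$ on their closed span is a strongly measurable function of that potential. The $z$-solutions in $\Lambda'$ that vanish outside $\Lambda'$ form the range of the projector $\car_{\Lambda'}-\Pi$. Hence $\kappa_z(\Lambda,\Lambda')=\|\car_\Lambda(\car_{\Lambda'}-\Pi)\|$ is measurable.

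\begin{thebibliography}{ASFH01}

\bibitem[AM93]{AM} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993), 245--278.

\bibitem[ASFH01]{ASFH} M.~Aizenman, J.~H. Schenker, R.~M. Friedrich and D.~Hundertmark. Finite-volume fractional-moment criteria for Anderson localization. \emph{Comm. Math. Phys.} 224 (2001), 219--253.

\bibitem[And58]{An} P.~W. Anderson. Absence of diffusion in certain random lattices. \emph{Phys. Rev.} 109 (1958), 1492--1505.

\bibitem[BFM99]{BFM} J.-M. Barbaroux, W.~Fischer and P.~M\"uller. Dynamical properties of random Schr\"odinger operators. arXiv:math-ph/9907002.

\bibitem[BES94]{BES} J.~Bellissard, A.~van Elst and H.~Schulz-Baldes. The noncommutative geometry of the quantum Hall effect. \emph{J. Math. Phys.} 35 (1994), 5373--5451.

\bibitem[CHK07]{CHK} J.-M. Combes, P.~D. Hislop and F.~Klopp. An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators. \emph{Duke Math. J.} 140 (2007), 469--498.

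\bibitem[DS01]{DS} D.~Damanik and P.~Stollmann. Multi-scale analysis implies strong dynamical localization. \emph{Geom. Funct. Anal.} 11 (2001), 11--29.

\bibitem[DJLS96]{DJLS} R.~del Rio, S.~Jitomirskaya, Y.~Last and B.~Simon. Operators with singular continuous spectrum IV. Hausdorff dimensions, rank one perturbations, and localization. \emph{J. Anal. Math.} 69 (1996), 153--200.

\bibitem[DK89]{DK} H.~von Dreifus and A.~Klein. A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124 (1989), 285--299.

\bibitem[ET72]{ET} J.~T. Edwards and D.~J. Thouless. Numerical studies of localization in disordered systems. \emph{J. Phys. C} 5 (1972), 807--820.

\bibitem[ESY09]{ESY} L.~Erd\H{o}s, B.~Schlein and H.-T. Yau. Local semicircle law and complete delocalization for Wigner random matrices. \emph{Comm. Math. Phys.} 287 (2009), 641--655.

\bibitem[FS83]{FS} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88 (1983), 151--184.

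\bibitem[GDB98]{GDB} F.~Germinet and S.~De Bi\`evre. Dynamical localization for discrete and continuous random Schr\"odinger operators. \emph{Comm. Math. Phys.} 194 (1998), 323--341.

\bibitem[GK01]{GK1} F.~Germinet and A.~Klein. Bootstrap multiscale analysis and localization in random media. \emph{Comm. Math. Phys.} 222 (2001), 415--448.

\bibitem[GK04]{GK2} F.~Germinet and A.~Klein. A characterization of the Anderson metal-insulator transport transition. \emph{Duke Math. J.} 124 (2004), 309--350.

\bibitem[GK06]{GK3} F.~Germinet and A.~Klein. New characterizations of the region of complete localization for random Schr\"odinger operators. \emph{J. Stat. Phys.} 122 (2006), 73--94.

\bibitem[Gua93]{Gu} I.~Guarneri. On an estimate concerning quantum diffusion in the presence of a fractal spectrum. \emph{Europhys. Lett.} 21 (1993), 729--733.

\bibitem[Kle08]{Kl} A.~Klein. Multiscale analysis and localization of random operators. In \emph{Random Schr\"odinger operators}, Panor. Synth\`eses 25, Soc. Math. France, 2008, 121--159.

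\bibitem[Ope26]{OAI} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[PF92]{PF} L.~Pastur and A.~Figotin. \emph{Spectra of random and almost-periodic operators}. Springer, 1992.

\bibitem[Weg81]{We} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44 (1981), 9--15.

\end{thebibliography}

\end{document}
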